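\documentclass[reqno,12pt]{amsart}

\usepackage[left=2.5cm, top=3cm, right=2.5cm, bottom=3cm]{geometry}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V_N}
\newcommand{\Q}{\mathcal Q_N}
\newcommand{\D}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\s}{\sigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Mixed $p$-spin dynamics at ergodic time scales]{BARRIERS AND PARTIAL EQUILIBRIUM FOR THE GLAUBER DYNAMICS OF MIXED $p$-SPIN GLASSES AT ERGODIC TIME SCALES}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
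We study the Metropolis and heat bath dynamics of an arbitrary mixed $p$-spin glass with $N$ Ising spins, at an arbitrary temperature. We prove that the logarithm of the time the dynamics takes to merge two Gibbs samples is a deterministic function of their overlap, up to an error of order $\sqrt N$. For generic models this function is asymptotically monotone. At a non-critical exponential time scale at which it explores a positive Gibbs mass, the dynamics started from a Gibbs sample is then in equilibrium on one branch of Parisi's tree. Its distance to full equilibrium follows a generalized arcsine law, whose parameter is a value of Parisi's distribution function.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the behavior of mean field spin glass dynamics at times long enough for the process to travel between the states that carry the Gibbs measure. Its starting point is the work of Fontes, Fr\'ometa and Zuazn\'abar~\cite{ffz} on a hierarchical random hopping dynamics for the non-cascading 2-GREM. They found that, in a range of temperatures, the dynamics is in {\em partial equilibrium}: it samples the Gibbs measure conditioned on a part of the low-lying configurations, and this part grows as the logarithm of the time runs through a window of width $\sqrt N$. The cascading case had been treated in~\cite{fg}.

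GREM dynamics, and the trap models on trees that preceded them~\cite{bd,sn,fgg}, are stand-ins for the Glauber dynamics of models such as the Sherrington--Kirkpatrick (SK) and $p$-spin glasses. They rest on a hypothesis from the physics literature~\cite{som,vv,loh}: the barrier between two equilibrium states is determined by their overlap and grows as the overlap decreases, so that the dynamics climbs Parisi's tree of states one level after another. In the stand-ins the tree is put in by hand. In a $p$-spin model it is a property of the Gibbs measure alone, and the statics says nothing about the paths that join two of its leaves.

The rigorous results known to us leave this hypothesis open. Limits at ergodic time scales have been obtained for trap models and for random hopping dynamics of the REM and the GREM~\cite{abg,fm,fgg,fg,ffz}. Aging on shorter scales is proved in~\cite{abc} for the random hopping dynamics of $p$-spin models, and in~\cite{cw,gay} for the Metropolis dynamics of the REM. For the Glauber dynamics of $p$-spin models there are exponential lower bounds on the worst-case mixing time~\cite{bj,sel,kw}. For the low temperature SK model, two recent preprints~\cite{oa1,oa2} place the mixing time from a typical equilibrium configuration between two stretched exponentials.

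We prove the hypothesis at the level of exponential time scales, for the true Glauber dynamics. There are three results.
\begin{itemize}
\item For every mixed $p$-spin model and every temperature, the barrier between two Gibbs samples is a deterministic function of their overlap, up to an error of order $\sqrt N$ with Gaussian tails.
\item Outside a set of logarithmic times of length of order $\sqrt N$, the dynamics is in partial equilibrium on a set defined by overlaps alone, unless that set has negligible mass.
\item For generic models that set is a branch of Parisi's tree, and the limit laws of the dynamics are explicit in terms of the Parisi measure.
\end{itemize}
No assumption is made on the degrees $p$ or on the number of steps of replica symmetry breaking. We do not compute the barrier function; see Remark~\ref{rem:limits}.

\subsection{The environment.}

Let $\V=\{-1,1\}^N$. The overlap $R(\s,\s')=N^{-1}\sum_i\s_i\s'_i$ takes values in $\Q=\{-1,-1+2/N,\dots,1\}$. Fix a {\em mixture} $\xi(q)=\sum_{p\geq1}\beta_p^2q^p$ with $\xi(1)=1$ and $\xi(2)<\infty$. The mixed $p$-spin model is the centered Gaussian field $H$ on $\V$ with
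\[
\E\,H(\s)H(\s')=N\xi(R(\s,\s')).
\]
The SK model is $\xi(q)=q^2$. For $\beta>0$ put
\[
\tau(\s)=e^{\beta H(\s)},\qquad Z=\sum_\s\tau(\s),\qquad G(\s)=\tau(\s)/Z .
\]
Given $H$, let $\s^1,\s^2,\dots$ be independent samples from $G$, and let $R_{\ell\ell'}=R(\s^\ell,\s^{\ell'})$. We write $\la\cdot\ra$ for the average over the samples at fixed $H$, and $\P$, $\E$ for the joint law of $H$ and the samples. The law of $R_{12}$ under $\P$ is called $\zeta_N$.

The mixture is {\em generic} if the constants and the monomials $q^p$ with $\beta_p\ne0$ span a dense subspace of $C[-1,1]$. In that case the following facts hold; see \cite[Chapters 2 and 3]{pan} and \cite{pan2}. The array $(R_{\ell\ell'})$ converges in distribution as $N\to\infty$, and $\zeta_N$ converges to the Parisi measure $\zeta$, which is carried by $[0,1]$. The limiting array is ultrametric, that is, $R_{12}\geq R_{13}\wedge R_{23}$. It also satisfies the Ghirlanda--Guerra identities: for bounded measurable $\phi$ and bounded measurable functions $f$ of $(R_{\ell\ell'})_{\ell,\ell'\le n}$,
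\begin{equation}\label{gg}
\E f\phi(R_{1,n+1})=\frac1n\,\E f\int\phi\,d\zeta+\frac1n\sum_{\ell=2}^n\E f\phi(R_{1\ell}).
\end{equation}
By ultrametricity, the balls $\{\s:R(\s^1,\s)>q\}$ are asymptotically nested or disjoint. They are the branches of Parisi's tree.

\subsection{Dynamics.}

Given $H$, let $X$ be the Markov jump process on $\V$ that jumps from $\s$ to each nearest neighbor $\s'$ at rate $c_e/\tau(\s)$, where $e=\{\s,\s'\}$ and
\begin{equation}\label{rates}
c_e=\tau(\s)\wedge\tau(\s'),\qquad\text{or}\qquad c_e=\frac{\tau(\s)\tau(\s')}{\tau(\s)+\tau(\s')},\qquad\text{or}\qquad c_e=1 .
\end{equation}
These are the {\em Metropolis}, {\em heat bath} and {\em random hopping} dynamics, respectively. All are reversible with respect to $G$. Let $P_t$ be the transition kernel and $\|\cdot\|$ the total variation distance, with values in $[0,1]$. Set
\[
d_t(\s,\s')=\|P_t(\s,\cdot)-P_t(\s',\cdot)\|,
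\]
which is nonincreasing in $t$.

\begin{definition}
The {\em barrier} between $\s$ and $\s'$ is
\[
B(\s,\s')=\log\,\inf\{t\geq1:\ d_t(\s,\s')\le 1/2\}.
\]
\end{definition}

The name refers to the Arrhenius law. Being defined through the dynamics, $B$ accounts for obstacles of entropy as well as of energy.

\subsubsection{Heuristics}
Write $H$ as a linear function of a standard Gaussian vector $J$. Conditioning on $\s^1$ and $\s^2$ multiplies the density of $J$ by $\tau(\s^1)\tau(\s^2)/Z^2$. This changes $J$ a great deal, and at low temperature we cannot describe the result. However, $\log Z$ is convex in $J$, so the conditional law is at least as concentrated as a Gaussian. Moving $J$ by a distance of order one changes all energies by $O(\sqrt N)$, and should change barriers by no more. By symmetry, the value around which $B$ concentrates can depend only on $R_{12}$.

The difficulty is that $B(\s^1,\s^2)$ has no evident Lipschitz bound in $J$. A small change of the rates may send the process started at $\s^1$ into a different valley; see~\cite{dp} for a related lack of robustness. We show that this is exponentially unlikely when $J$ is perturbed by noise {\em independent} of the samples. A displacement that does depend on the samples can then be hidden in the noise.

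\subsection{Results for the dynamics.}

Throughout, $C$ and $c$ denote positive constants that depend only on $\beta$.

\begin{theorem}[Barriers]\label{thm1}
For every mixture, every $\beta>0$, each dynamics in \eqref{rates} and every $N$, there is a deterministic function $b_N:\Q\to[0,\infty)$ with $b_N(1)=0$ and the following property. For $0\le x\le N$, with $\P$-probability at least $1-Ce^{-cx^2/N}$,
\begin{equation}\label{typical}
\begin{aligned}
d_t(\s^1,\s^2)&\le e^{-x/8}&&\text{whenever }\ \log t\geq b_N(R_{12})+x,\\
d_t(\s^1,\s^2)&\geq1-e^{-x/8}&&\text{whenever }\ 0\le\log t\le b_N(R_{12})-x .
\end{aligned}
\end{equation}
In particular, $\big(B(\s^1,\s^2)-b_N(R_{12})\big)/\sqrt N$ is tight.
\end{theorem}

A pair of configurations satisfying \eqref{typical} will be called {\em $x$-typical}. For $t>1$ let
\[
S_t(\s)=\{\s'\in\V:\ b_N(R(\s,\s'))<\log t\}.
\]
This set contains $\s$ and does not depend on the environment.

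\begin{theorem}[Partial equilibrium]\label{thm2}
In the setting of Theorem~\ref{thm1}, let $t>1$, $0\le x\le N$ and $S=S_t(\s^1)$, and put
\[
\varepsilon=\P\big[\,|b_N(R_{12})-\log t|\le2x\,\big]+e^{-cx^2/N}.
\]
Then
\begin{enumerate}
\item[(a)] $\E\Big[G(S)\,\big\|P_t(\s^1,\cdot)-G(\cdot\,|\,S)\big\|\Big]\le C\varepsilon$;
\item[(b)] $\E\,\Big|\,\big\|P_t(\s^1,\cdot)-G\big\|-\big(1-G(S)\big)\Big|\le C\varepsilon$;
\item[(c)] if $\mu$ is any initial law, possibly depending on $H$, and $f$ is the density with respect to $G$ of the mean occupation measure $t^{-1}\int_0^t\mu P_s\,ds$, then
\[
\E\Big[\one_{\{\s^2\in S\}}\Big(\big|\sqrt{f(\s^1)}-\sqrt{f(\s^2)}\big|\wedge1\Big)\Big]\le C\varepsilon .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The first term of $\varepsilon$ has integral at most $4x$ with respect to $\log t$. Thus $\varepsilon$ can be made smaller than any given constant outside a set of values of $\log t$ of Lebesgue measure $O(\sqrt N)$. Part (c) applies to the uniform initial law used in~\cite{ffz}. It says that, whatever the start, the time spent in $S$ is distributed in proportion to the Gibbs weights, up to a part that is asymptotically singular to $G$.
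\end{remark}

\begin{theorem}[Dynamics on Parisi's tree]\label{thm3}
Let $\xi$ be generic, let $\beta>0$, and consider the Metropolis or the heat bath dynamics. Every sequence of values of $N$ has a subsequence along which the following holds, for some continuous nonincreasing function $b:[-1,1]\to[0,\infty)$.
\begin{enumerate}
\item[(a)] $N^{-1}B(\s^1,\s^2)-b(R_{12})\to0$ in probability.
\end{enumerate}
Let $\gamma>0$ satisfy $\zeta(b=\gamma)=0$, let $t_N=e^{\gamma N+o(N)}$, and put $m=\zeta(b>\gamma)$.
\begin{enumerate}
\item[(b)] If $m\in\{0,1\}$, then $\|P_{t_N}(\s^1,\cdot)-G\|\to m$ in probability. Otherwise, for $0\le z\le1$,
\[
\P\big[\,\|P_{t_N}(\s^1,\cdot)-G\|\le z\,\big]\to\frac{\sin\pi m}{\pi}\int_0^zu^{m-1}(1-u)^{-m}\,du .
\]
\item[(c)] Suppose that $0<m<1$. Choose $q_\gamma$ with $b(q_\gamma)=\gamma$, so that $m=\zeta([0,q_\gamma])$, and let $\mathcal C=\{\s:R(\s^1,\s)>q_\gamma\}$. Start $X$ from $\s^1$. For $0<s_1<\dots<s_n$, the total variation distance between the law of $(X(s_1t_N),\dots,X(s_nt_N))$ given $(H,\s^1)$ and $G(\cdot\,|\,\mathcal C)^{\otimes n}$ tends to $0$ in probability. Moreover, $R(X(0),X(t_N))$ converges in distribution to $\zeta(\cdot\,|\,(q_\gamma,1])$.
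\end{enumerate}
\end{theorem}

The condition on $\gamma$ excludes at most countably many values. The last statement shows that the two-time overlap uncovers the Parisi measure from the top down as the time scale grows. The next result shows that the case $0<m<1$ does occur.

\begin{proposition}[Separation of scales]\label{prop:two}
Assume the setting of Theorem~\ref{thm3}.
\begin{enumerate}
\item[(a)] Suppose that $\zeta((q_0,1])>0$ and that $G^{\otimes2}(|R_{12}-q_0|\le2/N)\le e^{-\lambda N}$ with probability tending to $1$. Then $b(q)\geq\lambda$ for every $q<q_0$ in the support of $\zeta$.
\item[(b)] There is $p_0$ such that, if $\beta_p=0$ for $p<p_0$ and $\beta$ is large enough, then $0<m<1$ for all $\gamma$ in a nonempty open interval.
\end{enumerate}
\end{proposition}

The window in Theorem~\ref{thm1} has the same order as the one found in~\cite{ffz}, and in the stated generality it cannot be narrowed.

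\begin{proposition}[Sharpness]\label{prop:sharp}
Consider the random hopping dynamics of the SK model with $2\beta^2<1$. For any functions $a_N:\Q\to\R$ and any $x_N=o(\sqrt N)$, we have $\P[\,|B(\s^1,\s^2)-a_N(R_{12})|\le x_N]\to0$.
\end{proposition}

\begin{remark}\label{rem:limits}
Several questions remain open. We do not prove that $b_N/N$ converges, which is the reason for the subsequences. We do not describe the dynamics inside the critical windows, where \cite{fg,ffz} find K-processes or a random selection of states. From a uniform start we obtain only Theorem~\ref{thm2}(c). Finally, for the heat bath dynamics of the low temperature SK model, typical barriers are $o(N)$ by~\cite{oa1} and are expected to be of order $N^{1/3}$~\cite{rm}. Theorem~\ref{thm1} holds there, but is probably far from sharp.
\end{remark}

\begin{remark}
Some ingredients are borrowed. Lemma~\ref{lem:chain} is a form of the entropy method for random walks; see~\cite{bdky}. Resampling a small fraction of the disorder is the device behind stochastic stability~\cite{ac} and superconcentration~\cite{cha}. The law of the disorder given a Gibbs sample was described in~\cite{ds} for spherical models with finitely many steps of replica symmetry breaking; here we use only its log-concavity. Proposition~\ref{prop:two}(a) adapts the bottleneck argument of~\cite{bj}.
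\end{remark}

\subsection{Organization of the paper.}

Theorems~\ref{thm1}, \ref{thm2} and~\ref{thm3} are proved in Sections~\ref{sec:1}, \ref{sec:2} and~\ref{sec:3}. Section~\ref{sec:ex} contains the proofs of the two propositions.

\section{Proof of Theorem \ref{thm1}}\label{sec:1}

We begin with estimates that hold for each fixed $H$. For a function $v$ on $\V$ with values in a Euclidean space, let
\[
\D(v)=\sum_{e=\{\s,\s'\}}\frac{c_e}{Z}\,|v(\s)-v(\s')|^2
\]
be the Dirichlet form. Let $k_t(\s,\s')=P_t(\s,\s')/G(\s')$, which is symmetric, and let
\[
v_t(\s)=\big(\sqrt{P_t(\s,\rho)}\big)_{\rho\in\V}\in\R^{\V}.
\]
When their arguments are omitted, $d_t$, $k_t$ and $B$ are evaluated at $(\s^1,\s^2)$.

\begin{lemma}\label{lem:chain}
For all $s,t>0$ and all $v$,
\begin{align}
&\big\la k_t\,|v(\s^1)-v(\s^2)|^2\big\ra\le2t\,\D(v),\label{k1}\\
&\big\la(1-d_t)^2\,|v(\s^1)-v(\s^2)|^2\big\ra\le4t\,\D(v),\label{k2}\\
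&d_s(\s,\s')\le|v_s(\s)-v_s(\s')|,\qquad \D(v_s)\le\frac N{4s},\qquad\sum_{k\geq0}se^k\,\D(v_{se^k})\le N.\label{k3}
\end{align}
In particular,
\begin{equation}\label{k4}
\big\la(1-d_t)^2d_s^2\big\ra\le Nt/s .
\end{equation}
\end{lemma}

\begin{proof}
The left side of \eqref{k1} equals $2(v,v-P_tv)_{L^2(G)}$, so \eqref{k1} follows from the spectral theorem. By Jensen's inequality,
\begin{align*}
k_{2t}(\s,\s')=\sum_\rho G(\rho)k_t(\s,\rho)k_t(\s',\rho)&\geq\Big(\sum_\rho\sqrt{P_t(\s,\rho)P_t(\s',\rho)}\Big)^2\\
&\geq(1-d_t(\s,\s'))^2 .
\end{align*}
Together with \eqref{k1} at time $2t$, this gives \eqref{k2}.

The first claim in \eqref{k3} is the usual comparison of the total variation and Hellinger distances. For the others, let $f_t$ be the density with respect to $G$ of the law of $X(t)$, for some initial law. Differentiating the relative entropy in time and using $(a-a')(\log a-\log a')\geq4(\sqrt a-\sqrt{a'})^2$, we get
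\begin{equation}\label{entropy}
4\int_0^\infty\D(\sqrt{f_t})\,dt\le\sum_\s G(\s)f_0(\s)\log f_0(\s).
\end{equation}
Now $\D(v_t)=\sum_\rho G(\rho)\,\D\big(\sqrt{k_t(\rho,\cdot)}\big)$, and $k_t(\rho,\cdot)$ is the density of the process started at $\rho$. Hence
\[
4\int_0^\infty\D(v_t)\,dt\le\sum_\rho G(\rho)\log\frac1{G(\rho)}\le N .
\]
The Hellinger distance decreases under a Markov kernel, so $\D(v_t)$ is nonincreasing in $t$. Integrating over $[0,s]$, and over the intervals $[se^{k-1},se^k]$, we obtain the remaining claims in \eqref{k3}. Finally, \eqref{k4} is \eqref{k2} with $v=v_s$.
\end{proof}

Let $1\le\kappa\le N/2$ and $\delta=\kappa/N$. Let $H^\circ$ be a copy of $H$ independent of $(H,\s^1,\s^2)$, and set
\[
\hat H=\sqrt{1-\delta}\,H+\sqrt\delta\,H^\circ .
\]
Objects built from $\hat H$ carry a hat. In particular $\hat B$ is the barrier in the environment $\hat H$ between $\s^1$ and $\s^2$, which are still sampled from $G$.

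\begin{proposition}\label{prop:stab}
For all $y\geq0$, we have $\P[\,|B-\hat B|>y\,]\le CNe^{C\kappa-y/2}$.
\end{proposition}

\begin{proposition}\label{prop:conc}
Let $b_N(q)$ be the smallest median of $B$ under $\P[\,\cdot\,|\,R_{12}=q]$. Then for $0\le x\le N$,
\[
\P\big[\,|B-b_N(R_{12})|\geq x/2\,\big]\le Ce^{-cx^2/N}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm1}]
Clearly $b_N\geq0$ and $b_N(1)=0$. By enlarging $C$, we may assume that $x\geq\sqrt N$. Suppose that $R_{12}=q$ and $|B-b_N(q)|<x/2$, but that the pair is not $x$-typical. Write $a=b_N(q)$. Since $d_t$ is monotone, one of the following holds:
\[
d_{e^{a+x/2}}\le\tfrac12\ \text{ and }\ d_{e^{a+x}}>e^{-x/8},\qquad\text{or}\qquad 1-d_{e^{a-x}}>e^{-x/8}\ \text{ and }\ d_{e^{a-x/2}}>\tfrac12 .
\]
By \eqref{k4} and Markov's inequality, each of these events has probability at most $4Ne^{-x/4}$. There are $N+1$ values of $q$, and $8N(N+1)e^{-x/4}\le Ce^{-x^2/8N}$ for $\sqrt N\le x\le N$. Proposition~\ref{prop:conc} now gives the result.
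\end{proof}

\subsection{Proof of Proposition \ref{prop:stab}}

The pair $(H,\hat H)$ is exchangeable, so $H=\sqrt{1-\delta}\,\hat H+\sqrt\delta\,H'$ with $H'$ a copy of $H$ independent of $\hat H$. Let $D=H-\hat H$ and $\bar D=\sum_\s\hat G(\s)D(\s)$. Jensen's inequality gives $Z/\hat Z\geq e^{\beta\bar D}$. Therefore, for each dynamics in \eqref{rates} and $e=\{\s,\s'\}$,
\begin{equation}\label{ratios}
\frac{G(\s)}{\hat G(\s)}\le e^{\beta(D(\s)-\bar D)},\qquad\frac{c_e/Z}{\hat c_e/\hat Z}\le e^{-\beta\bar D}+e^{\beta(D(\s)-\bar D)}+e^{\beta(D(\s')-\bar D)} .
\end{equation}
Given $\hat H$, the variables $-\bar D$ and $D(\s)-\bar D$ are Gaussian, with mean at most $2\delta\|\hat H\|_\infty$ in absolute value and variance at most $4\kappa$. Put
\[
\Lambda=\exp\big(8\beta\delta\|\hat H\|_\infty+32\beta^2\kappa\big).
\]
It follows from \eqref{ratios} that
\begin{equation}\label{moments}
\E\Big[\Big(\frac{G(\s)}{\hat G(\s)}\Big)^4\,\Big|\,\hat H\Big]\le\Lambda,\qquad\E\Big[\frac{c_e}Z\,\Big|\,\hat H\Big]\le3\Lambda\,\frac{\hat c_e}{\hat Z}.
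\end{equation}
Also $\E\Lambda\le e^{C\kappa}$, because by Jensen's inequality
\[
\E e^{8\beta\delta\|H\|_\infty}\le\big(\E e^{8\beta\|H\|_\infty}\big)^\delta\le\big(2^{N+1}e^{32\beta^2N}\big)^\delta .
\]

\underline{Step one:} the barrier does not increase much. Let $s_k=e^{k+y}$ for $k\geq0$. If $k\le B<k+1$ and $\hat B>B+y$, then $d_{e^{k+1}}\le1/2$ and $\hat d_{s_k}>1/2$. We apply \eqref{k2} for the dynamics of $H$ to the function $\hat v_{s_k}$ built from the dynamics of $\hat H$. This gives
\[
G^{\otimes2}(\hat B>B+y)\le16\sum_{k\geq0}\big\la(1-d_{e^{k+1}})^2\hat d_{s_k}^{\,2}\big\ra\le64\,e^{1-y}\sum_{k\geq0}s_k\,\D(\hat v_{s_k}).
\]
The functions $\hat v_s$ depend only on $\hat H$. So by \eqref{moments}, and \eqref{k3} for $\hat H$, the conditional expectation of the last sum given $\hat H$ is at most
\[
3\Lambda\sum_{k\geq0}s_k\,\hat\D(\hat v_{s_k})\le3\Lambda N .
\]
We conclude that
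\begin{equation}\label{oneside}
\E\,G^{\otimes2}(\hat B>B+y)\le CNe^{C\kappa-y}.
\end{equation}

\underline{Step two:} the barrier does not decrease much. Let $A$ be the set of pairs for which $B>\hat B+y$. By exchangeability, the bound \eqref{oneside} also holds for $\E\,\hat G^{\otimes2}(A)$. By the Cauchy--Schwarz and Jensen inequalities,
\[
\big(\E\,G^{\otimes2}(A)\big)^2\le\E\,\hat G^{\otimes2}(A)\cdot\E\sum_\s\hat G(\s)\Big(\frac{G(\s)}{\hat G(\s)}\Big)^4 .
\]
The last factor is at most $\E\Lambda$ by \eqref{moments}. This and \eqref{oneside} prove the proposition. \qed

\subsection{Proof of Proposition \ref{prop:conc}}

Write $H(\s)=J\cdot\varphi(\s)$, where $J$ is a standard Gaussian vector in a finite dimensional Euclidean space and the vectors $\varphi(\s)$ are deterministic. Then $\hat H$ corresponds to $\hat J=\sqrt{1-\delta}\,J+\sqrt\delta\,J^\circ$. We write $B(J)$ for the barrier between $\s^1$ and $\s^2$ in the environment $J$.

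Let $\nu$ be the conditional law of $J$ given $(\s^1,\s^2)$. Its density is proportional to $e^{-U}$, where
\[
U(J)=\tfrac12|J|^2+2\log Z(J)-\beta J\cdot\big(\varphi(\s^1)+\varphi(\s^2)\big).
\]
Since $\log Z$ is convex, the Hessian of $U$ is at least the identity. Such measures satisfy
\begin{equation}\label{maurey}
\nu\big(\operatorname{dist}(\cdot,A)\geq r\big)\le e^{-r^2/4}/\nu(A)
\end{equation}
for all Borel sets $A$ and all $r>0$. This is the Pr\'ekopa--Leindler inequality applied to the functions $e^{\operatorname{dist}(\cdot,A)^2/4-U}$, $\one_Ae^{-U}$ and $e^{-U}$; see \cite[Chapter 2]{led}.

The isometries of the hypercube preserve the law of $H$, commute with the construction of the dynamics, and act transitively on the pairs with a given overlap. So the law of $B(J)$ under $\nu$ depends only on $R_{12}$, and $b_N(R_{12})$ is a median of it.

Let $\sqrt N\le\kappa\le N/2$. Then $\kappa\geq2$ and $N\le e^\kappa$. By Proposition~\ref{prop:stab} there is $C_1=C_1(\beta)\geq1$ such that, with $y=C_1\kappa$,
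\[
\P\big[\,|B(J)-B(\hat J)|>y\,\big]\le e^{-2\kappa}.
\]
Let $Q_J$ be the Gaussian law with mean $\sqrt{1-\delta}\,J$ and covariance $\delta I$. It is the law of $\hat J$ given $(J,\s^1,\s^2)$. For a given pair $(\s^1,\s^2)$, call $J$ {\em good} if
\[
Q_J\big(|B(\cdot)-B(J)|>y\big)\le e^{-\kappa}.
\]
By Markov's inequality, $J$ fails to be good with $\P$-probability at most $e^{-\kappa}$.

\begin{lemma}\label{lem:good}
If $J_1$ and $J_2$ are good and $|J_1-J_2|\le r:=\kappa/\sqrt{2N}$, then $|B(J_1)-B(J_2)|\le2y$.
\end{lemma}

\begin{proof}
The second moment of $dQ_{J_2}/dQ_{J_1}$ under $Q_{J_1}$ is at most $e^{r^2/\delta}=e^{\kappa/2}$. By the Cauchy--Schwarz inequality,
\[
Q_{J_2}\big(|B(\cdot)-B(J_1)|>y\big)\le e^{-\kappa/2}e^{\kappa/4}=e^{-\kappa/4}.
\]
As $e^{-\kappa/4}+e^{-\kappa}<1$, there is an environment in which the barrier is within $y$ of both $B(J_1)$ and $B(J_2)$.
\end{proof}

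Call the pair $(\s^1,\s^2)$ {\em regular} if the good $J$ have $\nu$-probability at least $3/4$. A pair fails to be regular with probability at most $4e^{-\kappa}$. For a regular pair, both sets
\[
A_-=\{J\text{ good}:B(J)\le b_N(R_{12})\},\qquad A_+=\{J\text{ good}:B(J)\geq b_N(R_{12})\}
\]
have $\nu$-probability at least $1/4$. By Lemma~\ref{lem:good}, a good $J$ at distance less than $r$ from both of them satisfies $|B(J)-b_N(R_{12})|\le2y$. Hence \eqref{maurey} yields
\[
\P\big[\,|B-b_N(R_{12})|>2C_1\kappa\,\big]\le5e^{-\kappa}+8e^{-\kappa^2/8N}\le13\,e^{-\kappa^2/8N}.
\]
This bound is trivially true for $\kappa<\sqrt N$ as well. Taking $\kappa=x/(5C_1)$ completes the proof. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec:2}

We may assume that $x\geq\sqrt N$, since otherwise $\varepsilon$ is bounded below. Then, if $c$ is small enough, $e^{-x/8}$ and $\sqrt{Ne^{-x}}$ are at most $C\varepsilon$. Let $\chi=\one_{\{\s^2\in S\}}$. By Theorem~\ref{thm1},
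\begin{equation}\label{chi}
\E[\chi\,d_s]\le C\varepsilon\quad\text{for }s\geq te^{-x},\qquad\quad\E\,|1-d_s-\chi|\le C\varepsilon\quad\text{for }t\le s\le te^x .
\end{equation}
From now on $s=te^x$. Since $\la k_t\ra=1$, the bounds \eqref{k1} and \eqref{k3} give
\begin{equation}\label{slow}
\la k_t\,d_s\ra\le\big(2t\,\D(v_s)\big)^{1/2}\le\sqrt{Ne^{-x}}\le C\varepsilon .
\end{equation}

\smallskip
(a) Fix $H$ and $\s^1$, and let $\|\cdot\|_1$ be the norm of $L^1(G)$. We first check that $S$ is almost invariant. The function $g=1-d_s(\s^1,\cdot)$ satisfies $|g(\s)-g(\s')|\le d_s(\s,\s')$. Hence $\|P_tg-g\|_1\le\la k_td_s\ra$, and
\[
\|P_t\one_S-\one_S\|_1\le2\|g-\one_S\|_1+\la k_td_s\ra .
\]
By reversibility, the measure $\sum_{\s\in S}G(\s)P_t(\s,\cdot)$ has density $P_t\one_S$ with respect to $G$. Comparing it with $G(S)P_t(\s^1,\cdot)$ and with $\one_SG$, we get
\[
G(S)\,\big\|P_t(\s^1,\cdot)-G(\cdot\,|\,S)\big\|\le\sum_{\s\in S}G(\s)\,d_t(\s^1,\s)+\tfrac12\|P_t\one_S-\one_S\|_1 .
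\]
The right side has expectation at most $C\varepsilon$ by \eqref{chi} and \eqref{slow}.

\smallskip
(b) We have $1-\|P_t(\s^1,\cdot)-G\|=\sum_\s G(\s)\big(k_t(\s^1,\s)\wedge1\big)$. The sum over $S$ is at most $G(S)$, and it falls short of $G(S)$ by at most
\[
\sum_{\s\in S}G(\s)\big(1-G(S)k_t(\s^1,\s)\big)_+=G(S)\,\big\|P_t(\s^1,\cdot)-G(\cdot\,|\,S)\big\| ,
\]
which is controlled by (a). The sum over the complement of $S$ has expectation
\[
\E\big[(k_t\wedge1)(1-\chi)\big]\le\E[k_td_s]+\E\,|1-d_s-\chi|\le C\varepsilon .
\]

\smallskip
(c) The map $f\mapsto\D(\sqrt f)$ is convex, and $\log(1/G)\le N+2\beta\|H\|_\infty$ everywhere. So \eqref{entropy} gives
\[
\D(\sqrt f)\le\frac{N+2\beta\|H\|_\infty}{4t}.
\]
Let $t'=te^{-x}$ and $\Delta=|\sqrt{f(\s^1)}-\sqrt{f(\s^2)}|\wedge1$. Then $\chi\Delta\le\chi d_{t'}+(1-d_{t'})\Delta$. The first term is handled by \eqref{chi}. By \eqref{k2} and $\E\|H\|_\infty\le2N$, the second has expectation at most $\sqrt{CNe^{-x}}\le C\varepsilon$. \qed

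\section{Proof of Theorem \ref{thm3}}\label{sec:3}

Here the dynamics is Metropolis or heat bath, so that $c_e\geq\frac12(\tau(\s)\wedge\tau(\s'))$ for $e=\{\s,\s'\}$. We first show that $b_N/N$ is asymptotically equicontinuous near the support of $\zeta$. Ultrametricity then forces it to be monotone.

\subsection{Regularity of $b_N$.}

Let $h(r)=-r\log r-(1-r)\log(1-r)$. For $0<r\le1$ put
\[
\eta(r)=h(r\wedge\tfrac12)+\beta\sqrt{24\,\xi'(1)\,r},\qquad\omega(r)=2\eta(r)+\sqrt{2\eta(r)/c},
\]
with $c$ as in Theorem~\ref{thm1}. Both vanish as $r\to0$. Call $q\in\Q$ {\em heavy} if $\zeta_N(\{q\})\geq N^{-2}$.

\begin{lemma}\label{lem:cont}
Fix $r$. For all large $N$ and all heavy $q$, the following hold.
\begin{enumerate}
\item[(i)] If $q\geq1-2r$, then $b_N(q)\le\eta(r)N+2N^{3/4}$.
\item[(ii)] If $\omega(r)\le1$, $q'\in\Q$ and $|q'-q|\le2r$, then $|b_N(q')-b_N(q)|\le2\omega(r)N$.
\end{enumerate}
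\end{lemma}

\begin{proof}
Write $\eta=\eta(r)$. Let $U(\s)$ be the Hamming ball of radius $rN$ around $\s$. It has at most $e^{h(r\wedge1/2)N}$ points. For $\s'\in U(\s)$, the variance of $H(\s)-H(\s')$ is at most $4\xi'(1)rN$. By a union bound, the event
\[
\Omega=\big\{|H(\s)-H(\s')|\le N\sqrt{24\,\xi'(1)\,r}\ \text{ for all }\s\text{ and all }\s'\in U(\s)\big\}
\]
has probability at least $1-2e^{-N}$.

Join $\s$ to $\s'\in U(\s)$ by a geodesic. By \eqref{k3}, $d_s(\s,\s')^2$ is at most $N$ times the sum of $|v_s(\rho)-v_s(\rho')|^2$ over the edges $\{\rho,\rho'\}$ inside $U(\s)$. On $\Omega$, for each edge $e$, the sum of $G(\s)$ over those $\s$ with $e\subset U(\s)$ is at most $2e^{\eta N}c_e/Z$. Therefore, on $\Omega$,
\begin{equation}\label{local}
\sum_\s G(\s)\max_{\s'\in U(\s)}d_s(\s,\s')^2\le2Ne^{\eta N}\D(v_s)\le N^2e^{\eta N}/s .
\end{equation}

(i) Take $x=N^{3/4}$ and $s=e^{\eta N+x}$. By \eqref{local} and Theorem~\ref{thm1}, outside an event of probability $o(N^{-2})$ the pair $(\s^1,\s^2)$ is $x$-typical and $d_s(\s^1,\cdot)\le1/4$ on $U(\s^1)$. As $q$ is heavy, both things happen together with $R_{12}=q$ for some realization. Since $\s^2\in U(\s^1)$ there, \eqref{typical} forces $b_N(q)-x<\log s$.

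(ii) Take $x=\omega(r)N$. On $\{R_{12}=q\}$, let $\rho\in U(\s^2)$ be obtained from $\s^2$ by flipping $N|q-q'|/2$ spins, chosen by a deterministic rule depending on $(\s^1,\s^2)$, so that $R(\s^1,\rho)=q'$. On $\Omega$, for fixed $\s^1$, the configurations $\s^2$ that produce a given $\rho$ have total Gibbs weight at most $e^{\eta N}G(\rho)$. Hence
\[
\P\big[\Omega,\ R_{12}=q,\ (\s^1,\rho)\text{ is not $x$-typical}\big]\le e^{\eta N}\,Ce^{-cx^2/N}\le Ce^{-\eta N}.
\]
By \eqref{local}, also $\P[\Omega,\ R_{12}=q,\ d_{e^x}(\s^2,\rho)>1/4]\le16N^2e^{-\eta N}$.

As $q$ is heavy, there is a realization with $R_{12}=q$ in which $(\s^1,\s^2)$ and $(\s^1,\rho)$ are both $x$-typical and $d_{e^x}(\s^2,\rho)\le1/4$. Suppose that $|b_N(q')-b_N(q)|>2x$, and let $\log t=b_N(q)\wedge b_N(q')+x$. Then one of $d_t(\s^1,\s^2)$, $d_t(\s^1,\rho)$ is at most $e^{-x/8}$ and the other is at least $1-e^{-x/8}$. Since $t\geq e^x$, we also have $d_t(\s^2,\rho)\le1/4$. This contradicts the triangle inequality.
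\end{proof}

Let $K$ be the support of $\zeta$. The points that are not heavy have total $\zeta_N$-mass $o(1)$. So, for each $r$ and all large $N$, every point of $K$ is within $r$ of a heavy point. By Lemma~\ref{lem:cont}(ii), for small $r$ the oscillation of $b_N/N$ on $\Q\cap[q-r,q+r]$ is then at most $4\omega(r)$, for every $q\in K$. By (i) with $r=1$, the values of $b_N/N$ there are bounded. A diagonal argument gives a subsequence and a continuous function $b$ on $K$ such that
\begin{equation}\label{limit}
b_N(q_N)/N\to b(q)\quad\text{whenever }q_N\in\Q\text{ and }q_N\to q\in K .
\end{equation}
We work along this subsequence from now on. Part (i) of the lemma also gives
\begin{equation}\label{upper}
b(q)\le\eta(r)\quad\text{for }q\in K\text{ and }(1-q)/2<r\le1 .
\end{equation}

\subsection{Monotonicity.}

Let $I$ and $I'$ be disjoint open intervals of positive $\zeta$-measure, with $I$ to the left of $I'$. In the limiting array, \eqref{gg} shows that $\{R_{12}\in I,\ R_{13}\in I'\}$ has probability $\frac12\zeta(I)\zeta(I')$. On this event $R_{23}=R_{12}$ by ultrametricity. Therefore
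\begin{equation}\label{triple}
\liminf_{N\to\infty}\P\big[R_{12}\in I,\ R_{23}\in I,\ R_{13}\in I'\big]>0 .
\end{equation}

Suppose that $q<q'$ belong to $K$ and that $b(q')>b(q)+4\theta$ for some $\theta\in(0,1)$. By \eqref{limit} we can choose $I\ni q$ and $I'\ni q'$ as above so that, for large $N$, the function $b_N/N$ is within $\theta$ of $b(q)$ on $I$ and within $\theta$ of $b(q')$ on $I'$. By \eqref{triple} and Theorem~\ref{thm1}, the event in \eqref{triple} occurs in some realization in which all three pairs are $\theta N$-typical. At time $t=e^{(b(q)+2\theta)N}$, the distances $d_t(\s^1,\s^2)$ and $d_t(\s^2,\s^3)$ are then $o(1)$, while $d_t(\s^1,\s^3)=1-o(1)$. This is impossible, so $b$ is nonincreasing on $K$.

Extend $b$ to $[-1,1]$, linearly on the gaps of $K$ and by constants beyond its extreme points. By \eqref{limit},
\begin{equation}\label{inprob}
b_N(R_{12})/N-b(R_{12})\to0\quad\text{in probability}.
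\end{equation}
With Theorem~\ref{thm1}, this proves part (a).

\subsection{Limit laws.}

Apply Theorem~\ref{thm2} with $t=t_N$ and $x=N^{3/4}$. By \eqref{inprob} and $\zeta(b=\gamma)=0$, we have $\varepsilon\to0$ and $\E\,G(S)\to1-m$. If $m\in\{0,1\}$, then $G(S)\to1-m$ in probability, and the claim follows from Theorem~\ref{thm2}(b).

Let $0<m<1$. Then $\zeta(\{q_\gamma\})=0$, and the sets $(q_\gamma,1]$ and $\{b<\gamma\}$ differ by a $\zeta$-null set. Hence $\E\,G(S\triangle\mathcal C)\to0$. Put $W=G(\mathcal C)$. We have
\[
\E W^n=\P\big[R_{1\ell}>q_\gamma\text{ for }\ell=2,\dots,n+1\big].
\]
This converges to a limit $M_n$, and \eqref{gg} gives $M_n=\frac{n-m}nM_{n-1}$. These are the moments of the Beta$(1-m,m)$ law. So $1-W$ converges in distribution to the Beta$(m,1-m)$ law, and part (b) follows from Theorem~\ref{thm2}(b).

The limit of $W$ has no atom at $0$, so $1/W$ is tight. Let $\pi=G(\cdot\,|\,\mathcal C)$. By Theorem~\ref{thm2}(a) and \eqref{chi}, for every sequence $t=e^{\gamma N+o(N)}$,
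\[
\|P_t(\s^1,\cdot)-\pi\|\to0\qquad\text{and}\qquad\sum_\s\pi(\s)\,d_t(\s^1,\s)\to0
\]
in probability. Consequently $\sum_\s\pi(\s)\|P_t(\s,\cdot)-\pi\|\to0$ in probability. Apply this with $t=(s_j-s_{j-1})t_N$, where $s_0=0$. The Markov property and induction on $n$ give the first statement of (c).

For the second, let $\phi$ be continuous, and put
\[
Y=\sum_{\s\in\mathcal C}G(\s)\phi(R(\s^1,\s)),\qquad a=\frac1{1-m}\int_{(q_\gamma,1]}\phi\,d\zeta .
\]
We have just seen that $\E\,\phi(R(X(0),X(t_N)))=\E[Y/W]+o(1)$. By \eqref{gg}, the limits $a_n=\lim\E[W^nY]$ satisfy
\[
a_0=aM_1,\qquad(n+1)a_n=(1-m)aM_n+na_{n-1}.
\]
By induction, $a_n=aM_{n+1}$. Thus $\E[g(W)(Y-aW)]\to0$ for every polynomial $g$, and hence for every continuous $g$. Take $g(w)=1/(w\vee\theta)$ and let $\theta\to0$. Since $|Y|\le W\|\phi\|_\infty$ and $1/W$ is tight, we get $\E[Y/W]\to a$. \qed

\section{Separation of scales and sharpness}\label{sec:ex}

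\subsection{Proof of Proposition \ref{prop:two}}

(a) Let $v(\s)=\one\{R(\s,\s^3)>q_0\}$. The jump rates are at most $1$, so
\[
\D(v)\le N\,G\big(|R(\cdot,\s^3)-q_0|\le2/N\big).
\]
Apply \eqref{k2} and average over $\s^3$. With probability tending to $1$,
\begin{equation}\label{gap}
\big\la(1-d_t)^2\,\one\{R_{13}>q_0\geq R_{23}\}\big\ra\le4tNe^{-\lambda N}.
\end{equation}
Suppose that $q\in K$, $q<q_0$ and $b(q)<\gamma<\lambda$, and let $t=e^{\gamma N}$. The right side of \eqref{gap} tends to $0$. Let $I$ be a small open interval around $q$. By \eqref{limit} and Theorem~\ref{thm1}, $d_t\one\{R_{12}\in I\}\to0$ in probability. So by \eqref{triple} with $I'=(q_0,2)$, the expectation of the left side of \eqref{gap} stays bounded away from $0$. This is a contradiction.

\smallskip
(b) Fix a small $\theta>0$. A greedy choice gives at least $2^{N-1}e^{-h(\theta/2)N}$ configurations whose mutual overlaps are at most $1-\theta$ in absolute value. The covariances of $H$ between them are at most $N(1-\theta)^{p_0}$. By Slepian's lemma and Gaussian concentration, with probability tending to $1$,
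\[
\frac1N\max H\geq\sqrt{2\big(\log2-h(\theta/2)\big)\big(1-(1-\theta)^{p_0}\big)}-o(1).
\]
Since $\sqrt{2\log2}>1.177$, the right side exceeds $1.17$ for suitable $\theta$ and all large $p_0$.

There are $e^{(\log2+h(1/4)+o(1))N}$ pairs with $|R(\s,\s')-\frac12|\le2/N$. For each of them, $H(\s)+H(\s')$ has variance at most $2N(1+2^{-p_0}+o(1))$. Since $2\sqrt{\log2+h(1/4)}<2.245$, a union bound shows that for large $p_0$ all these sums are at most $2.25N$, with probability tending to $1$. On these two events,
\[
G^{\otimes2}\big(|R_{12}-\tfrac12|\le2/N\big)\le4^Ne^{-0.09\beta N}.
\]

Let $q_*=\max K$. Gaussian integration by parts gives $\beta\,\E[1-\xi(R_{12})]=\E H(\s^1)/N\le2$. As $\xi(q)\le q$ on $[0,1]$, it follows that $1-q_*\le2/\beta$. For large $\beta$ we therefore have $q_*>1/2$, and \eqref{upper} gives
\[
b(q_*)\le\log2+\sqrt{48\,\xi'(1)\beta}.
\]
On the other hand, $0\in K$ because there is no external field \cite[Theorem 1]{auc}. Part (a) then gives $b(0)\geq0.09\beta-\log4$. So $b(q_*)<b(0)$ for large $\beta$. Since $b$ is continuous and both points lie in $K$, every $\gamma$ strictly between these two values has $0<m<1$. \qed

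\subsection{Proof of Proposition \ref{prop:sharp}}

Let $\mathbb Q$ be the law of $(H,\s^1,\s^2)$ defined by $d\mathbb Q/d\P=Z^2/\E Z^2$. For $2\beta^2<1$, the ratio $\E Z^2/(\E Z)^2$ is bounded and $\E Z/Z$ is tight~\cite{alr}. Hence events whose $\mathbb Q$-probability vanishes also have vanishing $\P$-probability.

Under $\mathbb Q$, given $(\s^1,\s^2)$, each $H(\s^i)$ is Gaussian with variance $N$ and mean at least $\beta N$. Also $\mathbb Q[\s^1=\s^2]\le2^{-N}e^{\beta^2N}\to0$. Put $M=\beta\max(H(\s^1),H(\s^2))$. It follows that, with $\P$-probability tending to $1$,
\[
\s^1\ne\s^2,\qquad M\geq\beta^2N/2,\qquad|M-a_N(R_{12})|>x_N+3\log N .
\]
So it suffices to show that $|B-M|\le3\log N$ with probability tending to $1$.

For the lower bound, let $t=\tau(\s^1)/N^2$. The process leaves $\s^1$ at rate $N/\tau(\s^1)$, so $P_t(\s^1,\s^1)\geq e^{-1/N}$. By stationarity, $\E P_t(\s^2,\s^1)=\P[\s^1=\s^2]\to0$. Thus $d_t\to1$ in probability. The same holds with the two samples exchanged, and so $B\geq M-2\log N$ with probability tending to $1$.

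For the upper bound, let $\bar v$ be the average of $v$ under the uniform measure. The Poincar\'e inequality on the hypercube gives $\sum_\s|v(\s)-\bar v|^2\le Z\D(v)$. By \eqref{k3},
\[
\sum_{k\geq0}\ \sum_{\s:\,N^2\tau(\s)\le e^k}G(\s)\,|v_{e^k}(\s)-\bar v_{e^k}|^2\le N^{-2}\sum_{k\geq0}e^k\,\D(v_{e^k})\le\frac1N .
\]
Hence, with probability tending to $1$, we have $|v_{e^k}(\s^i)-\bar v_{e^k}|\le1/4$ for $i=1,2$ and all integers $k\geq M+2\log N$. For such $k$ we get $d_{e^k}\le1/2$, and so $B\le M+2\log N+1$. \qed

\begin{thebibliography}{99}

\bibitem{ac} M.~Aizenman and P.~Contucci. On the stability of the quenched state in mean-field spin-glass models. {\em J. Stat. Phys.} 92 (1998).

\bibitem{alr} M.~Aizenman, J.~L. Lebowitz and D.~Ruelle. Some rigorous results on the Sherrington--Kirkpatrick spin glass model. {\em Comm. Math. Phys.} 112 (1987).

\bibitem{auc} A.~Auffinger and W.-K. Chen. On properties of Parisi measures. {\em Probab. Theory Related Fields} 161 (2015).

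\bibitem{abc} G.~Ben~Arous, A.~Bovier and J.~\v Cern\'y. Universality of the REM for dynamics of mean-field spin glasses. {\em Comm. Math. Phys.} 282 (2008).

\bibitem{abg} G.~Ben~Arous, A.~Bovier and V.~Gayrard. Glauber dynamics of the random energy model, I and II. {\em Comm. Math. Phys.} 235 and 236 (2003).

\bibitem{bj} G.~Ben~Arous and A.~Jagannath. Spectral gap estimates in mean field spin glasses. {\em Comm. Math. Phys.} 361 (2018).

\bibitem{bdky} I.~Benjamini, H.~Duminil-Copin, G.~Kozma and A.~Yadin. Disorder, entropy and harmonic functions. {\em Ann. Probab.} 43 (2015).

\bibitem{bd} J.-P. Bouchaud and D.~S. Dean. Aging on Parisi's tree. {\em J. Phys. I France} 5 (1995).

\bibitem{cw} J.~\v Cern\'y and T.~Wassmer. Aging of the Metropolis dynamics on the random energy model. {\em Probab. Theory Related Fields} 167 (2017).

\bibitem{cha} S.~Chatterjee. {\em Superconcentration and Related Topics}. Springer, 2014.

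\bibitem{ds} A.~Dembo and E.~Subag. Disordered Gibbs measures and Gaussian conditioning. Preprint, 2024.

\bibitem{dp} J.~Ding and Y.~Peres. Sensitivity of mixing times. {\em Electron. Commun. Probab.} 18 (2013).

\bibitem{ffz} L.~R. Fontes, S.~Fr\'ometa and L.~Zuazn\'abar. Asymptotic behavior of a low temperature non-cascading 2-GREM dynamics at extreme time scales. arXiv preprint, December 2020.

\bibitem{fgg} L.~R. Fontes, R.~J. Gava and V.~Gayrard. The K-process on a tree as a scaling limit of the GREM-like trap model. {\em Ann. Appl. Probab.} 24 (2014).

\bibitem{fg} L.~R. Fontes and V.~Gayrard. Asymptotic behavior and aging of a low temperature cascading 2-GREM dynamics at extreme time scales. {\em Electron. J. Probab.} 24 (2019).

\bibitem{fm} L.~R. Fontes and P.~Mathieu. K-processes, scaling limit and aging for the trap model in the complete graph. {\em Ann. Probab.} 36 (2008).

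\bibitem{gay} V.~Gayrard. Aging in Metropolis dynamics of the REM: a proof. {\em Probab. Theory Related Fields} 174 (2019).

\bibitem{kw} A.~Kouraich and S.~Warzel. Lower bound on the mixing time of $p$-spin glasses. arXiv:2605.14681.

\bibitem{loh} M.~Lederman, R.~Orbach, J.~M. Hammann, M.~Ocio and E.~Vincent. Dynamics in spin glasses. {\em Phys. Rev. B} 44 (1991).

\bibitem{led} M.~Ledoux. {\em The Concentration of Measure Phenomenon}. Amer. Math. Soc., 2001.

\bibitem{oa1} OpenAI. A typical-start upper bound for low-temperature SK Glauber dynamics. Preprint, github.com/openai/math, September 2026.

\bibitem{oa2} OpenAI. Stretched-exponential barriers for typical SK initial states. Preprint, github.com/openai/math, September 2026.

\bibitem{pan2} D.~Panchenko. The Parisi ultrametricity conjecture. {\em Ann. of Math.} 177 (2013).

\bibitem{pan} D.~Panchenko. {\em The Sherrington--Kirkpatrick Model}. Springer, 2013.

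\bibitem{rm} G.~J. Rodgers and M.~A. Moore. Distribution of barrier heights in infinite-range spin glass models. {\em J. Phys. A} 22 (1989).

\bibitem{sn} M.~Sasaki and K.~Nemoto. Analysis on aging in the generalized random energy model. {\em J. Phys. Soc. Japan} 69 (2000).

\bibitem{sel} M.~Sellke. Exponentially slow mixing of the low temperature SK model. arXiv:2511.22621.

\bibitem{som} H.~Sompolinsky. Time-dependent order parameters in spin-glasses. {\em Phys. Rev. Lett.} 47 (1981).

\bibitem{vv} D.~Vertechi and M.~A. Virasoro. Energy barriers in SK spin-glass model. {\em J. Phys. France} 50 (1989).

\end{thebibliography}

\end{document}
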